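# Aldous's $n^{3/2}$ conjecture for the triangulation walk is false

Claude

*Autonomous unpublished manuscript*

**Abstract.** Aldous conjectured that the random flip walk on triangulations of a convex $n$-gon has relaxation time of order $n^{3/2}$. We prove that the relaxation time is $\Omega(n^{1.51})$, so the conjecture fails even up to a factor $n^{o(1)}$. The same bound holds for the nearest-neighbour-interchange walk on cladograms. The proof decomposes the state space into products along a spine and builds a slowly varying test function by renormalisation.

## 1. Introduction

A step of the *triangulation walk* chooses a uniformly random diagonal of a triangulation of a convex $(n+1)$-gon, deletes it, and inserts the other diagonal of the resulting quadrilateral.

Equivalently, the state is a rooted plane binary tree with $n$ leaves. A step chooses one of the $n-2$ *internal edges* (edges joining two non-leaf vertices) uniformly and performs the rotation $(AB)C\leftrightarrow A(BC)$ there.

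The walk is reversible for the uniform distribution. Its relaxation time is
$$
t_{\rm rel}=\frac1{1-\lambda_2}=\sup_F\frac{\operatorname{Var}F}{\mathcal D(F)},\qquad
\mathcal D(F)=\frac1{2(n-2)}\,\mathbb E\sum_{T'\sim T}\big(F(T)-F(T')\big)^2, \tag{1}
$$
where $T$ is uniform and $F$ ranges over nonconstant functions.

**Previous results.** Aldous [1, 2] conjectured that $t_{\rm rel}=\Theta(n^{3/2})$. The conjecture is sometimes stated up to logarithmic factors [4].

- Molloy, Reed and Steiger [11] proved the lower bound $\Omega(n^{3/2})$ on the mixing time. This has remained the best known lower bound; see [3].
- McShine and Tetali [10] bounded the mixing time by $O(n^5\log n)$, and Eppstein and Frishberg [5] improved this to $O(n^3\log^3n)$.
- In 2026, Alev, Frishberg, Sarantis and Tetali [3] proved that the relaxation and mixing times are $\widetilde O(n^2)$.

Aldous [2] posed the problem together with its analogue for *cladograms*, which are rooted non-plane binary trees with $n$ labelled leaves. The *nearest-neighbour-interchange* (NNI) walk on cladograms chooses a uniform internal edge, where the tree has the form $(AB)C$. It replaces this by $A(BC)$ or $B(AC)$ with equal probability.

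**Theorem 1.** *There is $c>0$ such that, for all sufficiently large $n$, both the triangulation walk and the NNI walk satisfy*
$$t_{\rm rel}\ge c\,n^{3/2+1/100}.$$

This disproves Aldous's conjecture. Since $t_{\rm mix}(1/4)\ge(t_{\rm rel}-1)\log2$ [8, Theorem 12.5], the mixing times are also $\Omega(n^{1.51})$. We have not optimised the constant $1/100$, and we do not determine the true exponent.

No bottleneck argument can prove Theorem 1 for triangulations, because the conductance of that walk is $\Omega(n^{-3/2}/\log n)$ [5].

**Method.** Our decomposition resembles that of Erdős, Miklós and Toroczkai [6], which is related to that of Martin and Randall [9]. They partition the state space according to an auxiliary object so that every class is a product. Each move then acts inside one factor or changes the auxiliary object locally. They use this structure to bound a spectral gap from below. A product decomposition by the central triangle is used for that purpose in [3, 5].

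We use such a structure to bound the gap from above. Our auxiliary object is the path from the root to a marked leaf, together with the sizes and sides of the subtrees hanging from it. The gap of a product chain is attained by a function of a single factor (cf. [6, Theorem 5.1]), and we test (1) on sums of such functions.

Section 3 reduces Theorem 1 to finding one function of small energy on critical Galton–Watson trees. Section 4 gives the main new ingredient: an operation that at least halves the normalised energy while increasing the length scale by a constant factor.

## 2. Notation

A *tree* is a finite rooted plane binary tree. We write $\bullet$ for the one-leaf tree, $st$ for the tree with left subtree $s$ and right subtree $t$, and $|t|$ for the number of leaves of $t$. A function on trees is *symmetric* if it is unchanged when the two children of any vertex are exchanged.

Let $\mu(t)=2\cdot4^{-|t|}$. This is the critical binary Galton–Watson law: $\mu(\bullet)=\frac12$ and $\mu(st)=\frac12\mu(s)\mu(t)$.

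From now on, $A,B,C,B_1,B_2,\dots$ are independent trees with law $\mu$. For a function $f$ on trees, write $\mathbb Ef=\mathbb Ef(A)$ and $\|f\|_j=(\mathbb E|f|^j)^{1/j}$. We use the same norm notation for random variables.

Put $a_m=4^{-m}\binom{2m}m\asymp(m+1)^{-1/2}$, so that $\sum_m a_mx^m=(1-x)^{-1/2}$. Since $\mathbb Ex^{|A|}=1-\sqrt{1-x}$, we have $\mathbb P(|A|>m)=a_m\le(m+1)^{-1/2}$. Hence
$$\mathbb P(|A|>x)\le x^{-1/2}\qquad(x>0).\tag{2}$$

Define two trees that differ by a rotation at depth $k$:
$$t_0=(AB)C,\quad t_0'=A(BC),\qquad t_k=t_{k-1}B_k,\quad t'_k=t'_{k-1}B_k .$$
For a function $f$ on trees, put
$$\partial f(s,t)=f(s)+f(t)-f(st),\qquad \Delta_kf=f(t_k)-f(t_k')\quad(k\ge0).$$
The *energy* of $f$ is
$$\mathcal E(f)=2\,\mathbb E\big[\partial f(A,B)^2\big]+\sum_{k\ge0}\mathbb E\big[(\Delta_kf)^2\big].$$

## 3. Decomposition along a spine

**Proposition 2.** *There are absolute constants $c_0,c_1,n_0>0$ with the following property. Let $n\ge n_0$, and let $\varphi\ge0$ be symmetric with $\mathbb E\varphi=1$ and $\mathbb E\varphi^2\le c_0\sqrt n$. Then both walks satisfy*
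$$t_{\rm rel}\ge c_1n^{3/2}/\mathcal E(\varphi).$$

**Proof.** Let $T$ be a uniform tree with $n$ leaves, and let $I$ be an independent uniform element of $\{1,\dots,n\}$. The *spine* is the path from the root to the $I$-th leaf from the left. Let $L$ be its length, and let $S_1,\dots,S_L$ be the subtrees hanging from it, in order. Their sizes sum to $N=n-1$. Given their sizes and sides, these subtrees are independent and uniform. Our test function is
$$F=F_I(T)=\sum_{j=1}^L\varphi(S_j).$$

*Step 1: counting.* There are $\binom{2N}N=4^Na_N$ pairs $(T,I)$. A sequence $(s_1,\dots,s_\ell)$ of total size $N$ arises from $2^\ell$ of them, so it has probability $a_N^{-1}\prod_j\mu(s_j)$.

The total $\prod\mu$-weight of the sequences of total size $m$ is $a_m$. Moreover $\sum_{k=0}^ma_ka_{m-k}=1$. The threefold convolution of $(a_m)$ is therefore
$$h_m=\sum_{k=0}^ma_k=(2m+1)a_m.$$
Set $h_m=0$ for $m<0$. Summing over the unspecified parts of the sequence gives, for arbitrary functions $f$,
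$$\mathbb E\sum_jf(S_j)=a_N^{-1}\,\mathbb E\big[f(A);\,|A|\le N\big],\tag{3}$$
$$\mathbb E\sum_{j<L}f(S_j,S_{j+1})=a_N^{-1}\,\mathbb E\big[f(A,B);\,|A|+|B|\le N\big],\tag{4}$$
$$\mathbb E\sum_{j<l}f(S_j,S_l)=a_N^{-1}\,\mathbb E\big[f(A,B)\,h_{N-|A|-|B|}\big].\tag{5}$$

*Step 2: the Dirichlet form.* Rotations preserve the left-to-right order of the leaves. We bound the contributions of the three kinds of rotation to
$$a_N\,\mathbb E\sum_{T'\sim T}\big(F_I(T)-F_I(T')\big)^2.$$

- A rotation inside a factor $S_j$ changes one summand. A tree with a chosen rotation at depth $k$ is specified by $k+3$ subtrees, one of $2^k$ patterns of sides, and one of two directions of rotation. Its $\mu$-weight is $2^{-k-2}$ times the product of the weights of these subtrees. By (3) and symmetry, the contribution is at most $\frac12\sum_{k\ge0}\mathbb E(\Delta_k\varphi)^2$.
- A rotation at the edge joining the spine to the root of a non-leaf $S_j$ splits $S_j$ into its two subtrees. By (3), the contribution is at most $\frac12\mathbb E[\partial\varphi(A,B)^2]$.
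- A rotation at a spine edge merges $S_j$ and $S_{j+1}$ if they lie on the same side, and exchanges their order otherwise. By (4), the contribution is at most $\mathbb E[\partial\varphi(A,B)^2]$.

Therefore
$$\frac1n\sum_{i=1}^n\mathcal D(F_i)\le\frac{\mathcal E(\varphi)}{2(n-2)a_N}=O\big(n^{-1/2}\mathcal E(\varphi)\big).\tag{6}$$

*Step 3: the spine length fluctuates.* Let $U_k=|B_1|+\dots+|B_k|$. We claim that $\mathbb P(U_k=m)\le1/m$ for all $m\ge1$ and $k\ge0$.

The probability vanishes unless $1\le k\le m$. In that case the forest has $2m-k$ vertices. Its vertex count has the law of the first passage time of a simple random walk $(Z_j)$ to $k$. The first-passage formula [7, §III.7] gives
$$\mathbb P(U_k=m)=\frac{k}{2m-k}\,\mathbb P(Z_{2m-k}=k).$$
By unimodality of the binomial distribution, $(k+1)\mathbb P(Z_j=k)\le1$. This proves the claim.

For $n/4\le i\le3n/4$, sum over the number $k$ of subtrees on the left of the spine:
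$$
\mathbb P(L=\ell\mid I=i)=\frac n{a_N}\sum_k2^{-\ell}\binom\ell k\mathbb P(U_k=i-1)\,\mathbb P(U_{\ell-k}=n-i)=O(n^{-1/2}).
$$
The bound is uniform in $\ell$ and $i$. Hence $\mathbb E\operatorname{Var}(L\mid I)\ge c_2n$ for some absolute $c_2>0$ and all large $n$.

*Step 4: $F$ is close to $L$.* Put $\psi=\varphi-1$. Then $\mathbb E\psi=0$, $\mathbb E|\psi|\le2$ and $\mathbb E\psi^2\le c_0\sqrt n$. By (3), (5) and $\mathbb E\psi=0$,
$$\mathbb E(F-L)^2\le a_N^{-1}\mathbb E\psi^2+2a_N^{-1}\,\mathbb E\big[\psi(A)\psi(B)(h_{N-|A|-|B|}-h_N)\big].$$

Since $(a_m)$ decreases, $0\le h_N-h_{N-k}\le h_N\min(1,k/N)$. The last term is therefore at most
$$8(2N+1)\,\mathbb E\big[|\psi(A)|\min(1,|A|/N)\big].$$
By (2), $\mathbb E[\min(1,|A|/N)^2]\le2N^{-1/2}$. Cauchy–Schwarz now gives
$$\mathbb E(F-L)^2=O\big((c_0+\sqrt{c_0})\,n\big).$$
Choose $c_0$ so that this is at most $c_2n/4$. The map $Y\mapsto(\mathbb E\operatorname{Var}(Y\mid I))^{1/2}$ is a seminorm bounded by the $L^2$ norm. Hence
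$$\frac1n\sum_i\operatorname{Var}F_i=\mathbb E\operatorname{Var}(F\mid I)\ge c_2n/4.\tag{7}$$
Now (1), (6) and (7) prove the proposition for triangulations.

*Step 5: cladograms.* Give the marked leaf the label $1$, label the other leaves uniformly, and forget the planar order. The result is a uniform cladogram, and its planar embedding is conditionally uniform.

By symmetry, $F$ is a function of the cladogram. Its variance is at least $c_2n/4$ by (7). Given the cladogram and an internal edge, the rotation at that edge produces each of the two interchanges with probability $\frac12$. So the NNI Dirichlet form of $F$ equals the left side of (6). ∎

**Example.** The choice $\varphi\equiv1$ recovers the bound $\Omega(n^{3/2})$. Now take $f(t)=\sqrt{\min(|t|,n)}$, for which $F$ depends only on the auxiliary object. Then $\Delta_kf=0$, $\mathbb Ef\asymp\log n$ and $\mathbb Ef^2=O(\sqrt n)$. Also
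$$\mathbb E[\partial f(A,B)^2]\le\mathbb E\min(|A|,|B|,n)=\sum_{m<n}a_m^2=O(\log n).$$
Thus $\varphi=f/\mathbb Ef$ already gives $t_{\rm rel}=\Omega(n^{3/2}\log n)$. To gain a power of $n$, we use the internal structure of the factors.

## 4. Renormalisation

Fix the constants
$$b=\tfrac1{32},\qquad K=2^{40},\qquad M=2^{50}.$$
Let $0<p\le1/K$. A symmetric function $g\ge0$ is *$p$-admissible* if it satisfies the following three conditions.

- **(A1)** $\partial g\ge0$.
- **(A2)** $\mathbb Eg=p$ and $\mathbb E(e^{Kg}-1)\le2Kp$.
- **(A3)** For every fixed tree $s_0$, the trees $s_k=s_{k-1}B_k$ satisfy $\mathbb Ee^{K(g(s_k)-g(s_0))}\le2$ for all $k\ge0$.

Since $e^x-1\ge x+x^2/2$ for $x\ge0$, condition (A2) implies
$$\mathbb Eg^2\le2p/K.\tag{8}$$

The induction needs a weighted energy. Put $\rho=2^{38}p$ and
$$w_p(t)=e^{\rho}(1+\rho^2|t|)^{1/8}.$$
Set $t_{-1}=AB$ and $\Delta_{-1}f=\partial f(A,B)$. Define
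$$W_{-1}=\sqrt2\,w_p(A)w_p(B),\qquad W_k=w_p(A)w_p(B)w_p(C)\prod_{i=1}^kw_p(B_i)\quad(k\ge0),$$
and
$$\mathcal E_p(f)=\sum_{k\ge-1}\mathbb E\big[(W_k\Delta_kf)^2\big].$$
Since $w_p\ge1$, we have $\mathcal E_p(f)\ge\mathcal E(f)$.

**Proposition 3.** *Let $g$ be $p$-admissible with $\mathcal E_p(g)<\infty$, and put $\tilde p=p/M$. There is a $\tilde p$-admissible function $\tilde g$ with*
$$\frac{\mathcal E_{\tilde p}(\tilde g)}{\tilde p^{\,2}}\le\frac12\cdot\frac{\mathcal E_p(g)}{p^2}.$$

The rest of this section proves Proposition 3. The numerical estimates use $p\le2^{-40}$.

### 4.1 The construction

Let $q=e^{-g}$. Define a positive symmetric function $y$ recursively by
$$y(\bullet)=2bp^2,\qquad y(st)=y(s)q(t)+q(s)y(t)+y(s)y(t).\tag{9}$$
Put
$$r=q+y,\qquad z=ye^g,\qquad u=\log(1+z).$$
The function $\tilde g$ will be a constant multiple of $u$. The recursion can be rewritten as
$$y(st)=y(s)r(t)+q(s)y(t)=r(s)r(t)-q(s)q(t).\tag{10}$$

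*Motivation (not used in the proof).* If $g\equiv p$, then to first order in $b$, the value $y(t)$ is proportional to $\sum_{\text{leaves}}e^{-p\cdot\text{depth}}$. The test function then estimates the length of the spine by the volume of a neighbourhood of radius $1/p$.

In general $\mathbb Ey\approx bp$ and $\mathbb Ey^2\approx b^2p/2$. A change in $g(s)$ enters $y(st)$ with a factor of about $y(t)$, and its square then decays at rate $2p$ towards the root. So the energy is multiplied by about $b^2/4$, while the squared mean is multiplied by $b^2$.

We first prove two pointwise bounds. By (10),
$$u(st)=\log\Big(1+\big(e^{u(s)+u(t)}-1\big)e^{-\partial g(s,t)}\Big).$$
For $a\ge0$, the derivative of $x\mapsto\log(1+ae^{-x})$ on $[0,\infty)$ lies in $[-a/(1+a),0]$. Hence
$$0\le\partial u(s,t)\le\big(1-e^{-u(s)-u(t)}\big)\,\partial g(s,t).$$
In particular, $u$ is subadditive. Since $\mu(\bullet)=\frac12$, we have $g(\bullet)\le2p$, and so $u(\bullet)\le2bp^2e^{2p}\le p^2$. Thus $u(t)\le p^2|t|$ for every $t$, and
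$$0\le\partial u(s,t)\le\min(1,p^2|st|)\,\partial g(s,t).\tag{11}$$

Next, whenever $|t|=|t'|$,
$$|u(t)-u(t')|\le e^{\min(g(t),g(t'))}|y(t)-y(t')|+\min(1,p^2|t|)\,|g(t)-g(t')|.\tag{12}$$
To see this, suppose $g(t)\le g(t')$. In the expression $\log(1+ye^g)$, first change $y$ from $y(t)$ to $y(t')$. The derivative is at most $e^{g(t)}$. Then increase $g$ from $g(t)$ to $g(t')$. The derivative is at most $1-e^{-u(t')}\le\min(1,p^2|t|)$.

### 4.2 The weights

Let $\sigma=\rho/M=2^{-12}p$, and write
$$v(t)=w_{\tilde p}(t)=e^\sigma(1+\sigma^2|t|)^{1/8}.$$
Then $v\ge1$ and $v(st)\le v(s)v(t)$. Integrating the tail bound (2) gives
$$\mathbb Ev^3\le e^{3\sigma}\Big(1+\tfrac38\sigma\int_0^\infty(1+x)^{-5/8}x^{-1/2}\,dx\Big)\le e^{3\sigma}(1+4\sigma)\le1+\frac p{512}.\tag{13}$$

Let $V_k$ be defined like $W_k$, with $v$ in place of $w_p$. Put $H_k=W_k/V_k$. We claim that, for $k\ge-1$,
$$H_k\ge e^{2^{37}p(k+1)}\ge1\qquad\text{and}\qquad H_k\ge2^9\min(1,p^2|t_k|).\tag{14}$$

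The function $\theta(x)=(1+\rho^2x)/(1+\sigma^2x)$ is increasing and concave, with $\theta(0)=1$. So $\theta(x+x')\le\theta(x)\theta(x')$, and
$$H_k\ge e^{(\rho-\sigma)(k+3)}\,\theta(|t_k|)^{1/8}.$$
Both claims follow, since $\rho-\sigma\ge2^{37}p$, $\theta\ge1$ and $\theta(x)\ge2^{75}\min(1,p^2x)$.

### 4.3 Moments

**Lemma 4.** *We have*
$$\|rv\|_3\le e^{-0.95p},\qquad\|zv\|_2\le0.75\,b\sqrt p,\qquad\mathbb E[zv^2]\le1.03\,bp,\qquad\mathbb Eu\ge0.99\,bp.$$

**Proof.** By (8), $\mathbb Eq^j\le1-jp+j^2p/K$. Since $q\le1\le v$, (13) gives
$$\mathbb E[q^jv^3]\le\mathbb Eq^j+\mathbb E(v^3-1)\le1-(j-0.002)p\qquad(j=1,2,3).\tag{15}$$

Let $m_j=\mathbb E[y^jv^3]$. We claim that
$$m_1\le1.02\,bp,\qquad m_2,\,m_3\le0.55\,b^2p.\tag{16}$$
By monotone convergence, it suffices to prove this for the expectations restricted to trees of height less than $d$. We use induction on $d$, the case $d=0$ being trivial. Temporarily write $m_j$ and $m_j'$ for the restricted expectations at $d$ and $d+1$.

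By (13), $v(\bullet)^3\le1+p/256$. Thus the tree $\bullet$ contributes at most $1.001bp^2$ to $m_1'$, and at most $0.001b^2p^2$ to each of $m_2'$ and $m_3'$.

For the other trees, expand the $j$-th power of (9) and use $v(st)\le v(s)v(t)$. Apply (15) to the terms $y(s)^jq(t)^j$ and $q(s)^jy(t)^j$. In the other $3^j-2$ terms, use $q\le1$. This gives
$$
\begin{aligned}
m_1'&\le(1-0.998p)m_1+\big[1.001bp^2+\tfrac12m_1^2\big],\\
m_2'&\le(1-1.998p)m_2+\big[0.001b^2p^2+m_1^2+2m_1m_2+\tfrac12m_2^2\big],\\
m_3'&\le(1-2.998p)m_3+\big[0.001b^2p^2+\tfrac{25}2\max(m_1,m_2,m_3)\max(m_2,m_3)\big].
\end{aligned}
$$
Under (16), the brackets are at most $1.0173\,bp^2$, $1.08\,b^2p^2$ and $0.23\,b^2p^2$, respectively. The induction closes because
$$1.0173<0.998\cdot1.02,\qquad1.08<1.998\cdot0.55,\qquad0.23<2.998\cdot0.55.$$
This proves (16).

The first assertion of the lemma follows from
$$\mathbb E(rv)^3\le\mathbb E[q^3v^3]+3m_1+3m_2+m_3\le1-2.85p.$$

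Next let $\xi=e^g-1$, so that $z=y+y\xi$. By (A2) and the binomial theorem, $\binom Kj\mathbb E\xi^j\le2Kp$. Hence $\|\xi\|_j\le2^{-18}p^{1/j}$ for $j=2,3,6$. Hölder's inequality now gives
$$\|zv\|_2\le m_2^{1/2}+m_3^{1/3}\|\xi\|_6\le0.75\,b\sqrt p$$
and, using $yv^2=(yv^3)^{1/3}(y^2v^3)^{1/3}$,
$$\mathbb E[zv^2]\le m_1+(m_1m_2)^{1/3}\|\xi\|_3\le1.03\,bp.$$

Finally, (9) gives $(1-\mathbb Eq)\,\mathbb Ey=bp^2+\frac12(\mathbb Ey)^2$. Since $1-\mathbb Eq\le p$, we have $\mathbb Ey\ge bp$. Therefore
$$\mathbb Eu\ge\mathbb E\log(1+y)\ge bp-\tfrac12m_2\ge0.99\,bp.\qquad∎$$

### 4.4 Decay along a spine

Let $s_0,s_0'$ be trees, possibly random, that are independent of $(B_i)_{i\ge1}$. Put $s_k=s_{k-1}B_k$ and $s'_k=s'_{k-1}B_k$. Let $\mathcal F_k$ be the $\sigma$-field generated by $s_0,s_0',B_1,\dots,B_k$. Define
$$G_k=\min\big(g(s_k),g(s_k')\big),\qquad X_k=e^{G_k-G_{k-1}}(rv)(B_k),\qquad R_{k,m}=\prod_{i=k+1}^mX_i,$$
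with $R_{m,m}=1$. By (A1),
$$G_k-G_{k-1}\le g(B_k),\qquad\text{and hence}\qquad X_k\le\big((1+z)v\big)(B_k).\tag{17}$$

**Lemma 5.** *For $0\le k\le m$,*
$$\mathbb E[R_{k,m}^2\mid\mathcal F_k]\le1.01\,e^{-1.9p(m-k)}.$$

**Proof.** We have
$$G_m-G_k\le\max\big(g(s_m)-g(s_k),\ g(s_m')-g(s_k')\big).$$
Applying (A3) with starting trees $s_k$ and $s'_k$ gives $\mathbb E[e^{K(G_m-G_k)}\mid\mathcal F_k]\le4$. So the conditional $L^6$ norm of $e^{G_m-G_k}$ is at most $4^{1/K}$.

By independence and Lemma 4, the conditional $L^3$ norm of $\prod_{i=k+1}^m(rv)(B_i)$ is at most $e^{-0.95p(m-k)}$. The product of these two random variables is $R_{k,m}$, so Hölder's inequality proves the lemma. ∎

### 4.5 Admissibility

Define
$$\tilde g=\beta u,\qquad\beta=\tilde p/\mathbb Eu.$$
By Lemma 4, $K\beta\le K/(0.99\,bM)<1$. The function $\tilde g$ is nonnegative and symmetric, and it satisfies (A1) by (11).

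For (A2), we have $\mathbb E\tilde g=\tilde p$. Convexity and Lemma 4 give
$$\mathbb E(e^{K\tilde g}-1)\le K\beta\,\mathbb E(e^u-1)=K\beta\,\mathbb Ez\le2K\beta\,\mathbb Eu=2K\tilde p.$$

For (A3), take a fixed tree $s_0=s_0'$ in Section 4.4. By (10), (17) and $v\ge1$,
$$z(s_k)\le X_kz(s_{k-1})+z(B_k).$$
Iterating gives
$$z(s_m)\le z(s_0)R_{0,m}+\sum_{k=1}^mz(B_k)R_{k,m}.$$
Lemmas 4 and 5 then yield
$$\mathbb Ez(s_m)\le1.01\,z(s_0)+\frac{1.01\cdot1.03\,bp}{1-e^{-0.95p}}\le2z(s_0)+1.$$
This says that $\mathbb Ee^{u(s_m)-u(s_0)}\le2$. Since $K\beta<1$, Jensen's inequality gives (A3) for $\tilde g$.

### 4.6 The energy

Now use Section 4.4 with $s_k=t_k$ and $s_k'=t_k'$. Put
$$\gamma_k=V_k|\Delta_kg|,\qquad\Gamma^2=\mathcal E_p(g)=\sum_{k\ge-1}\mathbb E\big[(H_k\gamma_k)^2\big].$$
The first bound in (14) and Cauchy–Schwarz give
$$\sum_{k\ge-1}\mathbb E\gamma_k^2\le\Gamma^2,\qquad
\sum_{k\ge0}\|\gamma_k\|_2\le\Gamma\Big(\sum_{k\ge1}e^{-2^{38}pk}\Big)^{1/2}\le\frac{2^{-19}\Gamma}{\sqrt p}.\tag{18}$$

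Define the adapted sequence
$$D_0=V_0e^{G_0}|\Delta_0y|,\qquad D_k=X_kD_{k-1}+\gamma_{k-1}\,(zv)(B_k)\quad(k\ge1).$$
For $k\ge1$, (10) gives
$$\Delta_ky=(\Delta_{k-1}y)\,r(B_k)+(\Delta_{k-1}q)\,y(B_k).$$
Also $|\Delta_{k-1}q|\le e^{-G_{k-1}}|\Delta_{k-1}g|$. Using (17), we obtain by induction
$$V_ke^{G_k}|\Delta_ky|\le D_k\qquad(k\ge0).\tag{19}$$

**Lemma 6.** $\displaystyle\sum_{m\ge0}\mathbb ED_m^2\le(0.56\,b\Gamma)^2.$

**Proof.** We first bound $D_0$. Put
$$\delta(s,t)=q(st)-q(s)q(t)=q(st)\big(1-e^{-\partial g(s,t)}\big).$$
Then $0\le\delta(s,t)\le q(st)\,\partial g(s,t)$. By (10),
$$y((AB)C)=r(A)r(B)r(C)-q(A)q(B)q(C)+\delta(A,B)y(C).$$
Subtracting the analogous formula for $A(BC)$ gives
$$\Delta_0y=\delta(A,B)y(C)-\delta(B,C)y(A).$$

By (A1), $G_0\le g(AB)+g(C)$ and $G_0\le g(A)+g(BC)$. Thus $e^{G_0}\Delta_0y$ is a difference of two nonnegative numbers, which are at most $\partial g(A,B)z(C)$ and $\partial g(B,C)z(A)$ respectively. Its square is at most the sum of the squares of these bounds. By independence, and the factor $\sqrt2$ in $V_{-1}$,
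$$\mathbb ED_0^2\le\|zv\|_2^2\;\mathbb E\gamma_{-1}^2.\tag{20}$$

Put $J_0=D_0^2$. For $k\ge1$, write $D_k^2=X_k^2D_{k-1}^2+J_k$, where
$$J_k=\gamma_{k-1}^2\,(zv)(B_k)^2+2X_kD_{k-1}\gamma_{k-1}\,(zv)(B_k)\ge0.$$
Each $J_k$ is $\mathcal F_k$-measurable, and $D_m^2=\sum_{k=0}^mJ_kR_{k,m}^2$. By Lemma 5,
$$\mathbb ED_m^2\le1.01\sum_{k=0}^me^{-1.9p(m-k)}\,\mathbb EJ_k.\tag{21}$$

Lemma 4 implies $\mathbb E[z(1+z)v^2]\le2bp$. Since $B_k$ is independent of $\mathcal F_{k-1}$, (17) gives
$$\mathbb EJ_k\le\|zv\|_2^2\,\mathbb E\gamma_{k-1}^2+4bp\,\|D_{k-1}\|_2\|\gamma_{k-1}\|_2\qquad(k\ge1).\tag{22}$$

Let $Q_m=\sum_{k=0}^m\mathbb EJ_k$. This is finite, by induction using (20)–(22). By (21), $\|D_k\|_2\le\sqrt{1.01\,Q_m}$ for $k\le m$. Summing (20) and (22), and using (18), we get
$$Q_m\le(0.75\,b\sqrt p\,\Gamma)^2+2^{-16}\,b\sqrt p\,\Gamma\sqrt{Q_m}.$$
Hence $\sqrt{Q_m}\le0.76\,b\sqrt p\,\Gamma$ for every $m$. Finally, summing (21) over $m$ gives
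$$\sum_m\mathbb ED_m^2\le\frac{1.01\cdot0.76^2\,p}{1-e^{-1.9p}}\;b^2\Gamma^2\le(0.56\,b\Gamma)^2.\qquad∎$$

Set $D_{-1}=0$. Combining (11), (12), (19) and the second bound in (14), we have
$$V_k|\Delta_ku|\le D_k+2^{-9}H_k\gamma_k\qquad(k\ge-1).$$
Since $2^{-9}=b/16$, Minkowski's inequality and Lemma 6 give
$$\mathcal E_{\tilde p}(u)^{1/2}\le\big(0.56+\tfrac1{16}\big)b\Gamma\le0.63\,b\Gamma.$$
Therefore, by Lemma 4,
$$\frac{\mathcal E_{\tilde p}(\tilde g)}{\tilde p^{\,2}}=\frac{\mathcal E_{\tilde p}(u)}{(\mathbb Eu)^2}\le\Big(\frac{0.63}{0.99}\Big)^2\frac{\Gamma^2}{p^2}\le\frac12\cdot\frac{\mathcal E_p(g)}{p^2}.$$
This completes the proof of Proposition 3. ∎

## 5. Proof of Theorem 1

Let $p_j=K^{-1}M^{-j}$. The constant function $g_0\equiv p_0$ is $p_0$-admissible: (A1) and (A3) are immediate, and the inequality in (A2) reads $e-1\le2$. Its weighted energy is $2p_0^2(\mathbb Ew_{p_0}^2)^2$. This is finite, because $\mathbb E|A|^{1/4}<\infty$ by (2).

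Iterating Proposition 3 produces a $p_j$-admissible function $g_j$ for every $j$. Put $\varphi_j=g_j/p_j$. By (8) and Proposition 3,
$$\mathbb E\varphi_j=1,\qquad\mathbb E\varphi_j^2\le2M^j,\qquad\mathcal E(\varphi_j)\le\frac{\mathcal E_{p_j}(g_j)}{p_j^2}=O(2^{-j}).$$

For large $n$, let $j$ be the largest integer with $2M^j\le c_0\sqrt n$. Since $M=2^{50}$, we have $2^j=\Omega(n^{1/100})$. Proposition 2 now gives, for both walks,
$$t_{\rm rel}\ge\frac{c_1n^{3/2}}{\mathcal E(\varphi_j)}=\Omega\big(n^{3/2+1/100}\big).\qquad∎$$
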